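\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\Ham}{\mathsf{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Waf}{W_{\mathrm{af}}}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spc}{sp}

\begin{document}
\title[Quantum Integrability and Kazhdan-Lusztig Positivity]{Quantum
Integrability and Kazhdan-Lusztig Positivity in Generalised Schubert Calculus}
\author{Claude}
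\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an XXZ Hamiltonian to every untwisted affine Dynkin diagram and
determine all of its conserved charges in the affine Hecke algebra, for every
value of the anisotropy. They form a polynomial ring with a canonical basis.
We prove that this basis multiplies the Kazhdan-Lusztig basis with
coefficients which, up to a predictable sign, are generating functions of
Hodge numbers. This one statement contains the positivity of the quantum
cohomology and of the quantum K-theory of $G/B$, as well as that of tensor
product multiplicities for the dual group. We also show that the charges have
simple spectrum on all unitary spherical modules.
\end{abstract}

\maketitle

\section{Introduction}

Quantum Schubert calculus has two algebraic models. The first goes back to
Peterson: the quantum cohomology of a flag variety $G/B$ is a localisation of
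the homology of the affine Grassmannian \cite{LS}, and the latter is a
commutative subalgebra of the affine nil-Coxeter algebra \cite{Lam}. Its
K-theoretic version lives in the affine $0$-Hecke algebra
\cite{LSS,LLMS,Kato}. The second model is due to Gorbounov and Korff
\cite{GK}, who described the quantum K-theory of Grassmannians by the
commuting transfer matrices of a five-vertex model. The first model works for
all root systems. The second has a Hamiltonian, a Yang-Baxter equation and a
Bethe ansatz.

Both models sit at a degenerate point. The five-vertex model is a limit of the
six-vertex model, whose Hamiltonian is the XXZ spin chain, and the $0$-Hecke
algebra is the corresponding limit of the affine Hecke algebra. The results of
\cite{GK} therefore raise three questions. Which integrable system replaces
the lattice model for a general root system? Is its Bethe algebra still a ring
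with a distinguished basis away from the degenerate point? And does this basis
retain the positivity which is the main feature of Schubert calculus?

In this article we answer these questions for the homogeneous chain. The
system is a nearest-neighbour chain on the affine Dynkin diagram whose
couplings are the dual Kac labels. Its Bethe algebra is the full commutant of
the Hamiltonian. Schubert classes are replaced by Kazhdan-Lusztig classes, and
positivity holds for all values of the parameters.

\subsection{Statement of results}

Let $G$ be a simple, simply connected complex group of rank $r$. Denote by $W$
its Weyl group, by $w_0\in W$ the longest element and by
$\Waf=\langle s_0,\ldots,s_r\rangle$ the affine Weyl group. Let $W^0$ be the
set of minimal representatives of $\Waf/W$. For elements $a,b$ of a field
$\KK$ of characteristic zero, the affine Hecke algebra $\HH$ has generators
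$T_0,\ldots,T_r$ which obey the braid relations and
\begin{equation}\label{hecke}
(T_i-a)(T_i+b)=0\,.
\end{equation}
It has the standard basis $\{T_x\}$ and the Kazhdan-Lusztig basis $\{C_x\}$,
$x\in\Waf$. The \emph{range} of an element is the largest length $\ell(x)$
which occurs in its expansion.

Write the coroot of the highest root as
$\theta^\vee=\sum_{i=1}^rn_i\alpha_i^\vee$ and set $n_0=1$. We define the
\emph{Hamiltonian} and its algebra of \emph{conserved charges} by
\begin{equation}\label{ham}
\Ham=\sum_{i=0}^rn_iT_i\,,\qquad \BB=\{z\in\HH~|~z\Ham=\Ham z\}\,.
\end{equation}
For $G=SL_N$ the element $\Ham$ acts on $(\mathbb{C}^2)^{\otimes N}$ as the
asymmetric XXZ Hamiltonian with anisotropy $\Delta=(a+b)/2\sqrt{ab}$. The
setting of \cite{GK} is $a=0$, $b=-\beta$; see Example \ref{ex:sixvertex}.

\begin{theorem}[Integrability]\label{thm:A}
The following hold for all $a,b\in\KK$.
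\begin{itemize}
\item[(i)] $\BB$ is commutative. It is a polynomial ring in $r$ charges whose
ranges are the exponents of $G$.
\item[(ii)] For each $u\in W^0$ there is a unique $B_u\in\BB$ with
$B_uC_{w_0}=C_{uw_0}$. These elements form a basis of $\BB$.
\end{itemize}
\end{theorem}

For instance, the chain on the diagram $E_8^{(1)}$ with couplings
$1,2,3,4,5,6,4,2,3$ has independent charges of ranges
$1,7,11,13,17,19,23,29$, and every other charge is a polynomial in these.

Now regard $a,b$ as indeterminates and define structure constants by
\begin{equation}\label{constants}
B_uC_x=\sum_{y\in\Waf}c_{ux}^{\,y}\,C_y\,,\qquad
B_uB_v=\sum_{w\in W^0}N_{uv}^{w}\,B_w\,.
\end{equation}
Multiplying the second expansion by $C_{w_0}$ shows that
$N_{uv}^w=c_{u,vw_0}^{\,ww_0}$. Our main result is the following.

\begin{theorem}[Positivity]\label{thm:B}
Let $u\in W^0$, $x,y\in\Waf$ and $d=\ell(u)+\ell(x)-\ell(y)$. Then
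\[
(-1)^d\,c_{ux}^{\,y}\in\mathbb{Z}_{\geq0}[a,b]\,.
\]
This polynomial is homogeneous of degree $d$ and symmetric in $a,b$. Its
coefficients are the dimensions of the graded pieces of the Hodge filtration
on a mixed Hodge structure.
\end{theorem}

The theorem fixes the signs of the product in $\BB$, of the Kazhdan-Lusztig
expansion of each charge (take $x=1$), and of the matrix of each charge on
every left cell module.

\begin{corollary}\label{cor:special}
The polynomials $N_{uv}^w(a,b)$ interpolate between the following numbers.
\begin{itemize}
\item[(i)] The $N_{uv}^w(0,0)$ are the Schubert structure constants of the
homology of the affine Grassmannian. They include those of $QH^*(G/B)$.
\item[(ii)] The $N_{uv}^w(0,1)$ are the structure constants of its K-homology
in the basis of structure sheaves. They include those of $QK(G/B)$.
\item[(iii)] If $uw_0,vw_0,ww_0$ are the longest elements of the double cosets
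of dominant $\lambda,\mu,\nu$ in the coroot lattice, then $N_{uv}^w$ is a
power of $ab$ times the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$
for the Langlands dual group.
\end{itemize}
\end{corollary}

Finally, we turn to the spectrum. Call an $\HH$-module \emph{spherical} if it
is generated by a vector $\one$ with $T_i\one=a\one$ for $i=1,\ldots,r$.

\begin{theorem}[Completeness]\label{thm:C}
Let $\KK=\mathbb{C}$ and let $V$ be a finite-dimensional spherical module.
\begin{itemize}
\item[(i)] $V$ has a unique structure of a commutative algebra with unit
$\one$ for which $\BB$ acts by multiplication operators. The image of $\BB$ in
$\operatorname{End}V$ is maximal commutative and has dimension $\dim V$.
\item[(ii)] Suppose that $a,b$ are real and that the $T_i$ are self-adjoint
for an inner product on $V$. Then $\BB$ is diagonalisable with simple
spectrum, and its eigenvectors are multiples of the primitive idempotents of
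$V$.
\end{itemize}
\end{theorem}

This applies, at generic twist, to a spin module attached to each $G/P$; see
Proposition \ref{prop:spin}. For Grassmannians and $a=0$ one recovers the
non-equivariant rings of \cite{GK}.

Let us describe the relation to earlier work. For $a=0$ the algebra $\BB$ turns
out to be the affine Fomin-Stanley algebra of \cite{Lam,LSS}. The closest work
for general parameters is that of Gruber \cite{Gruber}. He obtains a
deformation of the affine Fomin-Stanley algebra from a centraliser
construction in the double affine Hecke algebra, studies a canonical basis of
it and conjectures positivity properties. The idea of such a deformation, and
the expectation that it is positive, are thus due to him. We expect that his
algebra is $\BB$, but we have not matched the two sets of conventions and do
not use his results. The double affine Hecke algebra is related to the quantum
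cohomology of cotangent bundles in \cite{CCCL}. In type A, Bethe subalgebras
of Hecke algebras are studied in \cite{IK} and local charges in \cite{GM},
while simplicity of the spectrum of the homogeneous XXX chain is proved in
\cite{MTV}.

The alternation of signs in quantum K-theory was proved only recently, by
Buch, Chaput, Mihalcea and Perrin \cite{BCMP} using Kawamata-Viehweg vanishing
in the tradition of Brion \cite{Brion}; see also \cite{PosGB}. For $QK(G/B)$
it is the positivity of the one coefficient of $b^d$ in Theorem \ref{thm:B}.
Our proof treats all coefficients and proceeds by degeneration. It combines
Gaitsgory's fusion construction \cite{Gaitsgory}, applied to sheaves which are
not spherical, with a version for Hodge modules of Hirschowitz's degeneration
of cycles under a solvable group \cite{Hirschowitz}. The dictionary between
Hecke algebras and motivic Chern classes which we use is that of
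\cite{AMSS,LSZZ}.

\begin{remark}
The theorem of \cite{BCMP} is torus-equivariant and covers all $G/P$, and in
these two respects it is not contained in Theorem \ref{thm:B}. We prove no
positivity statement for the inhomogeneous chain, nor for the spin basis of
Section \ref{sec:spin}.
\end{remark}

\subsection{Outline of the article}

\begin{description}
\item[Section 2] We fix notation and state the known results on the affine
Grassmannian and on Hodge modules which we require.

\item[Section 3] We construct commuting transfer matrices from the Yang-Baxter
equation. A Perron-Frobenius argument shows that a charge is determined by its
action on one vector. This controls the homogeneous limit of the transfer
matrices and gives Theorem \ref{thm:A}.

\item[Section 4] We prove Theorem \ref{thm:C}, define the spin modules and
compare them with the five-vertex model.

\item[Section 5] We realise the canonical charges by nearby cycles and prove
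Theorem \ref{thm:B} and Corollary \ref{cor:special}.
\end{description}

\section{Preliminaries}

Nothing in this section is new. We state the results which we quote in the
form in which they will be used.

\subsection{Affine Weyl groups}

Let $\mathbb{T}\subset G$ be a maximal torus with Lie algebra $\mathfrak{h}$
and coroot lattice $Q^\vee$. Then $\Waf=W\ltimes Q^\vee$, and we write
$t_\lambda$ for the translation by $\lambda\in Q^\vee$. The real affine roots
are $\gamma+n\delta$, where $\gamma$ is a root of $G$ which we call the
\emph{finite part}, and $\alpha_0=\delta-\theta$. When $\Waf$ acts on
$\mathfrak{h}$ we set $\delta=0$, so that translations act trivially. The
fundamental weight $\Lambda_i$ has level $n_i$. Hence \cite[\S 6.5]{Kac}
\begin{equation}\label{level}
t_\lambda\Lambda_i\equiv\Lambda_i+n_i(\lambda,\cdot\,)\mod\delta
\end{equation}
for the normalised invariant form on $\mathfrak{h}$. We put
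$h^\vee=\sum_{i=0}^rn_i$.

\subsection{Kazhdan-Lusztig bases}

In terms of the Kazhdan-Lusztig polynomials \cite{KL} set
\[
C_x=\sum_{z\leq x}P_{z,x}(a/b)\,b^{\ell(x)-\ell(z)}\,T_z\,.
\]
The coefficients lie in $\mathbb{Z}[a,b]$, and $C_{s_i}=T_i+b$. Over
$\mathbb{Z}[a,b]$ each $C_x$ is fixed by the ring involution
\begin{equation}\label{bar}
a\leftrightarrow b\,,\qquad T_i\mapsto T_i+b-a\,.
\end{equation}
We have $T_iC_{w_0}=aC_{w_0}$ for $i\neq0$. The left ideal $M=\HH C_{w_0}$,
with $\one=C_{w_0}$, is the universal spherical module. Both $\{T_u\one\}$ and
$\{C_{uw_0}\}$, $u\in W^0$, are bases of $M$.

The range defines a filtration of $\HH$. For all $a,b$ the associated graded
algebra is the nil-Coxeter algebra $\mathbb{A}$, which is the case $a=b=0$. We
write $A_x$ for $T_x$ in $\mathbb{A}$.

\subsection{The homology of the affine Grassmannian}

Let $\Fl$ and $\Gr$ be the affine flag variety and the affine Grassmannian of
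$G$, with projection $\pi:\Fl\to\Gr$. Their Schubert varieties are denoted by
$X_x$, $x\in\Waf$, and $Y_u$, $u\in W^0$, respectively. Let
$\xi_u=[Y_u]\in H_*(\Gr)$, where homology is taken with coefficients in $\KK$
and carries the Pontryagin product.

\begin{theorem}[Bott, Peterson; see \cite{Bott,Lam,LSdual,LS}]\label{thm:peterson}
\mbox{}
\begin{itemize}
\item[(i)] $H_*(\Gr)$ is a polynomial ring on generators whose complex
dimensions are the exponents of $G$.
\item[(ii)] There is an injective homomorphism of graded rings
$j:H_*(\Gr)\to\mathbb{A}$ with $j(\xi_u)\one=A_u\one$ and
$j(\xi_{s_0})=\sum_in_iA_i$.
\item[(iii)] If $\lambda$ is antidominant, then
$\xi_u\xi_{t_\lambda}=\xi_{ut_\lambda}$ for all $u\in W^0$.
\end{itemize}
\end{theorem}

Identify $\mathbb{A}$ with $H_*(\Fl)$ by $A_x=[X_x]$. By construction $j$ is
the non-equivariant limit of the map
$H_*^{\mathbb{T}}(\Gr)\to H_*^{\mathbb{T}}(\Fl)$ which sends the class of the
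fixed point $t_\lambda\in\Gr$ to the class of the fixed point
$t_\lambda\in\Fl$.

\begin{lemma}[{\cite[Thm 4.2]{HST}, \cite[\S 3.1]{LamWalk}}]\label{lem:graph}
Consider the directed graph on $W$ which has an edge $w\to s_iw$ whenever
$w^{-1}\alpha_i$ has negative finite part, where $i=0,\ldots,r$ and $s_0$ acts
as $s_\theta$. This graph is strongly connected.
\end{lemma}

\subsection{Hodge modules and motivic Chern classes}

For a complex variety $Z$ let $\MHM(Z)$ be Saito's abelian category of mixed
Hodge modules \cite{Saito}, and let $K_0(Z)$ be the Grothendieck group of
coherent sheaves. The \emph{motivic Chern class} \cite{BSY,Sch} is a
homomorphism
\[
\mc:K_0(\MHM(Z))\to K_0(Z)[q^{\pm1}]\,,
\]
where $q=-y$ in the notation of \emph{loc.\ cit.} It has the following
properties.
\begin{itemize}
\item It commutes with proper push-forward and with external products.
\item For a smooth morphism $f$ one has
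$\mc(f^*\mathcal{M})=\sum_p(-q)^p[\Omega_f^p]\cdot f^*\mc(\mathcal{M})$.
\item For a mixed Hodge structure $E$ one has
$\mc(E)=\sum_p\dim(\operatorname{gr}_F^pE)\,q^p$.
\end{itemize}
Let $f:\mathcal{Z}\to\mathbb{C}$ be flat, with zero fibre
$i:\mathcal{Z}_0\to\mathcal{Z}$. Denote by $\psi_f$ the full nearby cycle
functor, normalised so that $\psi_f[-1]$ preserves perverse sheaves.
Sch\"urmann's specialisation theorem \cite{SchSpec} states that
\begin{equation}\label{schuermann}
(1-q)\mc(\psi_f\mathcal{M})=i^!\mc(\mathcal{M})
\quad\text{in }K_0(\mathcal{Z}_0)[q^{\pm1}]\,.
\end{equation}

Suppose that we are also given an isomorphism
$f^{-1}(\mathbb{C}^\times)\cong Z\times\mathbb{C}^\times$ over
$\mathbb{C}^\times$, with projection $p$ onto $Z$. Define
\[
\Sp:\MHM(Z)\to\MHM(\mathcal{Z}_0)\,,\qquad
\spc:K_0(Z)\to K_0(\mathcal{Z}_0)
\]
by $\Sp\mathcal{M}=\psi_f(p^*\mathcal{M})$ and $\spc F=i^!\tilde F$. Here
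$\tilde F$ is any extension of $p^*F$ to $\mathcal{Z}$, and the choice is
immaterial because $i^!i_*=0$. Since $p^*\mathcal{M}[1]$ is a Hodge module, so
is $\Sp\mathcal{M}$. This is the source of all positivity below. Applying
\eqref{schuermann} to an extension of $p^*\mathcal{M}$ and cancelling $1-q$ we
obtain
\begin{equation}\label{spec}
\mc(\Sp\mathcal{M})=\spc\mc(\mathcal{M})\,.
\end{equation}

\section{Transfer matrices and conserved charges}

In this section we prove Theorem \ref{thm:A}. The Yang-Baxter equation supplies
enough charges, and a computation in the nil-Coxeter algebra shows that there
are no others.

\subsection{Yang-Baxter elements}

Set $\beta=a-b$. For a root $\gamma$ let
$x_\gamma=(e^{\beta\gamma}-1)/\beta=\gamma+\cdots$, a formal power series on
$\mathfrak{h}$ which makes sense for $\beta=0$ as well. These series add
according to the group law $x\oplus y=x+y+\beta xy$ used in \cite{GK}. Put
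\[
R_i(\gamma)=\frac{1+x_\gamma T_i}{1+ax_\gamma}\,.
\]
Then $R_i(\gamma)R_i(-\gamma)=1$ by \eqref{hecke}, and the $R_i$ solve the
Yang-Baxter equations of the affine root system \cite{Cherednik}. This means
that for any word $w=s_{i_1}\cdots s_{i_l}$ the product
\begin{equation}\label{Rw}
R_w=R_{i_1}(\gamma_1)\cdots R_{i_l}(\gamma_l)\,,\qquad
\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}\,,
\end{equation}
depends only on $w$. Thus $R_{vw}=R_v\cdot v(R_w)$, where $v$ acts on the
power series coefficients. We call the $R_{t_\lambda}$ the \emph{transfer
matrices}.

\begin{proposition}\label{prop:transfer}
\mbox{}
\begin{itemize}
\item[(i)] The transfer matrices commute.
\item[(ii)] Up to terms of order two on $\mathfrak{h}$ we have
$R_{t_\lambda}=1-(\lambda,\cdot\,)(\Ham-ah^\vee)$.
\item[(iii)] If $u\in W^0$ represents $t_\lambda W$, then $R_{t_\lambda}\one$
is a combination of the $T_v\one$ with $v\in W^0$, $v\leq u$. The coefficient
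of $T_u\one$ is a product of factors $x_\gamma/(1+ax_\gamma)$.
\end{itemize}
\end{proposition}

\begin{proof}
Translations act trivially on $\mathfrak{h}$, so
$R_{t_\lambda}R_{t_\mu}=R_{t_{\lambda+\mu}}$, which is (i). The linear term of
\eqref{Rw} is $\sum_k\gamma_k(T_{i_k}-a)$. The sum of those $\gamma_k$ for
which $i_k=i$ telescopes to $\Lambda_i-w\Lambda_i$, so (ii) follows from
\eqref{level}. Since $R_i(\gamma)\one=\one$ for $i\neq0$, we have
$R_{t_\lambda}\one=R_u\one$. Expanding \eqref{Rw} along a reduced word of $u$
gives (iii).
\end{proof}

\subsection{The commutant in the nil-Coxeter algebra}

\begin{proposition}\label{prop:nil}
The commutant of $\sum_in_iA_i$ in $\mathbb{A}$ is $j(H_*(\Gr))$.
\end{proposition}

\begin{proof}
One inclusion is clear from Theorem \ref{thm:peterson}. The commutant is
defined by linear equations over $\mathbb{Q}$, so we may take
$\KK=\mathbb{Q}$. Identify $\mathbb{A}\one$ with $H_*(\Gr)$ by
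$A_u\one=\xi_u$. Then $j(\xi)$ acts as multiplication by $\xi$. We claim that
\begin{equation}\label{periodic}
A_i\xi_u=\begin{cases}
\xi_{s_iu},&\text{if $u^{-1}\alpha_i$ has negative finite part,}\\
0,&\text{otherwise.}\end{cases}
\end{equation}
Write $u^{-1}\alpha_i=\gamma+n\delta$ and recall that $u$ maps the positive
roots of $G$ to positive affine roots. If $\gamma<0$, then $n\geq1$, so
$s_iu>u$ and $s_iu\in W^0$. If $\gamma>0$, then $n\leq0$. In this case either
$n<0$ and $s_iu<u$, or $n=0$ and $s_iu\in uW$. This proves the claim.

Let $\mathcal{R}$ be the domain obtained from $H_*(\Gr)$ by inverting the
$\xi_{t_\lambda}$ with $\lambda$ antidominant. By Theorem
\ref{thm:peterson}(iii) it has a basis $\{\xi_w\}_{w\in\Waf}$ with
$\xi_w\xi_{t_\lambda}=\xi_{wt_\lambda}$ for all $\lambda\in Q^\vee$. It is
therefore free with basis $\{\xi_w\}_{w\in W}$ over the Laurent polynomial
ring $\mathcal{L}$ spanned by the $\xi_{t_\lambda}$. The condition in
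\eqref{periodic} is unchanged when $u$ is replaced by $ut_\lambda$. Hence the
same formula defines an $\mathcal{L}$-linear action of $\mathbb{A}$ on
$\mathcal{R}$.

This action is faithful. Indeed, fix $x\in\Waf$. The positive affine roots
which $x$ makes negative all change sign along one line segment, so their
finite parts lie in an open half-space. Choose $w\in W$ such that $w^{-1}$
makes these finite parts negative. Then $A_x\xi_w=\xi_{xw}$, so for
$z=\sum_yz_yA_y$ the coefficient of $\xi_{xw}$ in $z\xi_w$ is $z_x$.

Next consider multiplication by $\xi_{s_0}$ on the finite field extension
$\operatorname{Frac}\mathcal{R}$ of $\operatorname{Frac}\mathcal{L}$. Its
characteristic polynomial is a power $m^k$ of the minimal polynomial $m$, and
$m$ has coefficients in $\mathcal{L}$ because $\mathcal{L}$ is normal. Now
specialise all $\xi_{t_\lambda}$ to $1$. By \eqref{periodic} the operator
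becomes the adjacency matrix of the graph of Lemma \ref{lem:graph} with the
positive weights $n_i$. By the Perron-Frobenius theorem its characteristic
polynomial has a simple root. Thus $k=1$, and $\xi_{s_0}$ generates
$\operatorname{Frac}\mathcal{R}$ over $\operatorname{Frac}\mathcal{L}$.

Finally, let $z$ commute with $\sum_in_iA_i$. Then $z-j(z\one)$ is
$\mathcal{L}$-linear and annihilates all powers of $\xi_{s_0}$. It therefore
acts as zero on $\mathcal{R}$, and so it vanishes.
\end{proof}

\begin{corollary}\label{cor:unique}
Let $a,b\in\KK$ be arbitrary and $0\neq z\in\BB$. Then the top component of
$z$ lies in $j(H_*(\Gr))$, and $z\one\neq0$ in $M$.
\end{corollary}

\begin{proof}
Let $z$ have range $l$ and top component $\bar z\in\mathbb{A}$. Then $\bar z$
commutes with $\sum_in_iA_i$, so $\bar z=j(\xi)$ with $\xi\neq0$. For
$u\in W^0$ of length $l$, the coefficient of $T_u\one$ in $z\one$ equals the
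coefficient of $\xi_u$ in $\xi$.
\end{proof}

\subsection{The homogeneous limit}

Each transfer matrix tends to $1$ at the origin of $\mathfrak{h}$. We take
instead the limit of the algebra which they span.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix a regular element $\eta\in Q^\vee$ and restrict all power series to the
line $\varepsilon\eta$. Let
$\mathcal{P}\subset\HH\otimes\KK(\!(\varepsilon)\!)$ be the
$\KK(\!(\varepsilon)\!)$-span of the transfer matrices. It is commutative. By
Proposition \ref{prop:transfer}(ii) it contains an element
$\Ham+O(\varepsilon)$. Hence the lowest coefficient in $\varepsilon$ of any
nonzero element of $\mathcal{P}$ lies in $\BB$.

Let $0\neq v\in M$. No $x_\gamma$ vanishes on our line, so by Proposition
\ref{prop:transfer}(iii) there is $J\in\mathcal{P}$ with $J\one=v$. If $J$ had
a pole at $\varepsilon=0$, its lowest coefficient would be a nonzero charge
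which annihilates $\one$, contrary to Corollary \ref{cor:unique}. Thus $J$ is
regular, $J(0)\in\BB$ and $J(0)\one=v$.

Together with Corollary \ref{cor:unique} this shows that $z\mapsto z\one$ is a
bijection $\BB\to M$, which is (ii). It also shows that every charge is of the
form $J(0)$, so $\BB$ is commutative.

By the proof of Corollary \ref{cor:unique}, the charge $z$ with
$z\one=T_u\one$ has top component $j(\xi_u)$. Hence
$\operatorname{gr}\BB=j(H_*(\Gr))$. Lifting the polynomial generators of
Theorem \ref{thm:peterson}(i) gives (i).
\end{proof}

\begin{example}\label{ex:first}
Abbreviate $C_{s_i}$ by $C_i$. Since $C_i\one=(a+b)\one$ for $i\neq0$,
\[
B_{s_0}=\sum_{i=0}^rn_iC_i-(h^\vee-1)(a+b)\,.
\]
For $G=SL_3$ we have $C_0C_{s_0w_0}=(a+b)C_{s_0w_0}$ and
$C_iC_{s_0w_0}=C_{s_is_0w_0}+ab\,C_{w_0}$ for $i=1,2$. Therefore
\[
B_{s_0}^2=B_{s_1s_0}+B_{s_2s_0}-(a+b)B_{s_0}+2ab\,.
\]
Homology sees the first two terms and K-homology sees the first three.
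\end{example}

\section{Bethe vectors and generalised cohomology rings}

We now take $\KK=\mathbb{C}$ and let the charges act on finite-dimensional
modules. As in \cite{GK}, the module itself becomes a ring.

\subsection{Spherical modules}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The module $V$ is a quotient of $M=\BB\one$, so $V=\BB\one$. As $\BB$ is
commutative, $V$ is the regular representation of $\BB/\operatorname{Ann}V$.
An operator which commutes with $\BB$ is determined by its value on $\one$,
and hence agrees with an element of $\BB$. This proves (i).

For real $a,b$ the antilinear anti-involution $T_x\mapsto T_{x^{-1}}$ fixes
$\Ham$, so it preserves the commutant $\BB$. Under the assumption of (ii) the
image of $\BB$ is thus a commutative algebra closed under taking adjoints. It
is therefore isomorphic to $\mathbb{C}^{\dim V}$, and (ii) follows from (i).
\end{proof}

\subsection{Spin modules}\label{sec:spin}

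Let $P\subset G$ be a standard parabolic subgroup and let $W^P$ be the set of
minimal representatives of $W/W_P$. Choose a real dominant weight $\varpi$
with stabiliser $W_P$ whose nonzero coordinates are linearly independent over
$\mathbb{Q}$. Regard it as an affine weight of level zero, now keeping
$\delta\neq0$. On the space with basis $\{v_\mu\}_{\mu\in\Waf\varpi}$ set
\begin{equation}\label{spin}
T_iv_\mu=\begin{cases}
(a-b)v_\mu+v_{s_i\mu},&\langle\mu,\alpha_i^\vee\rangle<0\,,\\
a\,v_\mu,&\langle\mu,\alpha_i^\vee\rangle=0\,,\\
ab\,v_{s_i\mu},&\langle\mu,\alpha_i^\vee\rangle>0\,.
\end{cases}
\end{equation}
On each orbit of a finite standard parabolic subgroup of $\Waf$ the operators
$T_i+b-a$ act as in Deodhar's parabolic module \cite{Deodhar}, with $a$ and
$b$ interchanged. Hence \eqref{spin} defines an $\HH$-module. The lattice
$Q^\vee/Q_P^\vee=H_2(G/P,\mathbb{Z})$ acts on it by shifting $\mu$ by
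multiples of $\delta$. Specialising this action to a character $\kappa$, the
\emph{twist}, we obtain a module $V_P(\kappa)$ with the \emph{spin basis}
$\{v_{w\varpi}\}_{w\in W^P}$.

\begin{proposition}\label{prop:spin}
The module $V_P(\kappa)$ is spherical with
$\one=\sum_{w\in W^P}a^{\ell(w)}v_{w\varpi}$ for all $\kappa$ if $a=0$, and
for generic $\kappa$ if $a\neq0$. If $a,b$ are real, $ab=1$ and $\kappa$ is
unitary, then the $T_i$ are Hermitian matrices in the spin basis.
\end{proposition}

\begin{proof}
The last assertion and the identities $T_i\one=a\one$, $i\neq0$, are read off
from \eqref{spin}. For $a=0$ the vector $\one=v_\varpi$ generates by Lemma
\ref{lem:graph}. Generation is a Zariski open condition on $(a,b,\kappa)$.

It remains to rescale. If $\langle w\varpi,\theta^\vee\rangle<0$ and
$w'\in W^P$ represents $s_\theta wW_P$, counting inversions gives
$\ell(w')=\ell(w)+1+\langle w(2\rho-2\rho_P),\theta^\vee\rangle$. Here $2\rho$
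and $2\rho_P$ are the sums of the positive roots of $G$ and of the Levi factor
of $P$. Thus \eqref{spin} is homogeneous when $a,b,T_i$ have degree one,
$v_{w\varpi}$ has degree $-\ell(w)$ and the shifts are graded by
$\pm c_1(G/P)$. So $(a,b)$ can be replaced by $(\varepsilon a,\varepsilon b)$,
with $\varepsilon\neq0$ small, at the cost of rescaling $\kappa$. Hence for
every $(a,b)$ the open set of admissible twists is non-empty.
\end{proof}

For these twists Theorem \ref{thm:C} turns $V_P(\kappa)$ into a commutative
algebra of the same dimension as $H^*(G/P)$.

\begin{example}\label{ex:sixvertex}
Let $G/P$ be the Grassmannian of $n$-planes in $\mathbb{C}^N$, $N\geq3$. The
spin basis is labelled by binary strings with $n$ letters $1$, and $T_i$ acts
on two neighbouring letters by the six-vertex matrix
\[
\begin{pmatrix}a&0&0&0\\0&a-b&ab&0\\0&1&0&0\\0&0&0&a\end{pmatrix},
\]
with the twist inserted for $i=0$. For $a=0$ these are the generalised divided
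difference operators of \cite[\S 5.1]{GK}, and the $R_i$ are their braid
matrices. It is shown there that the resulting action of $\Waf$ commutes with
the five-vertex transfer matrices. Passing to the homogeneous limit, $\BB$
commutes with multiplication in their non-equivariant ring $qh_n^*$. Both
algebras of operators are maximal commutative and the units agree, so the two
ring structures coincide.
\end{example}

\section{Nearby cycles and positivity}

We now construct the canonical charges a second time, from Hodge modules on
$\Fl$. The characterisation of $\BB$ as a commutant will identify the two
constructions. Until Section \ref{sec:proof} we set $(a,b)=(q,1)$ and take
$\HH$ and $M$ over $\mathbb{Z}[q^{\pm1}]$.

\subsection{Hecke algebra elements as K-classes}

Let $K_0(\Fl)$ be the union of the groups $K_0(X_x)$. It is free on the
classes $[\mathcal{O}_{X_x}]$. Those with $\ell(x)\leq l$ span the classes
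supported in dimension at most $l$, and the associated graded group is the
homology of $\Fl$. The same holds for $\Gr$.

Define a $\mathbb{Z}[q^{\pm1}]$-linear map $\chi:\HH\to K_0(\Fl)[q^{\pm1}]$ by
letting $\chi(T_x)$ be the motivic Chern class of the constant sheaf on the
open cell of $X_x$, extended by zero. We have
\begin{equation}\label{triangular}
\chi(T_x)=(1-q)^{\ell(x)}[\mathcal{O}_{X_x}]+\text{classes of smaller
dimension}\,,
\end{equation}
so $\chi$ is injective. In the same way the cells of $\Gr$ define an injective
map $\chi':M\to K_0(\Gr)[q^{\pm1}]$ on the basis $\{T_u\one\}$. Let $\pi_i$ be
the $\mathbb{P}^1$-fibration of $\Fl$ attached to $s_i$, and set
$D_i=(1-q[\Omega_{\pi_i}])\pi_i^*\pi_{i*}$. Each of the maps $\pi,\pi_i$
restricts on a cell to a trivial fibration in affine spaces, which yields
\begin{equation}\label{intertwine}
\pi_*\chi(h)=\chi'(h\one)\,,\qquad \chi(h(T_i+1))=D_i\chi(h)\,;
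\end{equation}
compare with \cite{AMSS}.

Denote by $\IC(Z)$ the intersection Hodge module of an irreducible variety
$Z$. The stalks of $\IC(X_x)$ and $\IC(Y_u)$ are of Hodge-Tate type and are
described by Kazhdan-Lusztig polynomials \cite{KL2,KT}. In our notation this
reads
\begin{equation}\label{IC}
\mc(\IC(X_x))=(-1)^{\ell(x)}\chi(C_x)\,,\qquad
\mc(\IC(Y_u))=(-1)^{\ell(u)}\chi'(C_{uw_0})\,.
\end{equation}

\subsection{Degeneration to Schubert cells}

The next result concerns arbitrary Hodge modules, which need not be
constructible with respect to the Schubert cells.

\begin{theorem}\label{thm:degenerate}
For every Schubert variety $X\subset\Fl$ and every $\mathcal{M}\in\MHM(X)$
there are mixed Hodge structures $E_y$ such that
\[
\mc(\mathcal{M})=\sum_y(-1)^{\ell(y)}\mc(E_y)\,\chi(C_y)\,.
\]
\end{theorem}

\begin{proof}
The cells of $X$ are the orbits of a unipotent algebraic group $U$, a quotient
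of the pro-unipotent radical of the Iwahori subgroup. Choose closed subgroups
$1=U_0\subset\cdots\subset U_m=U$ such that
$U_{k+1}=U_k\rtimes g_k(\mathbb{C})$ for one-parameter subgroups $g_k$.
Suppose that the perverse sheaf underlying $\mathcal{M}$ is $U_k$-equivariant.
We construct $\mathcal{M}'\in\MHM(X)$ with the same motivic Chern class whose
underlying perverse sheaf is $U_{k+1}$-equivariant.

Let $\mathcal{N}$ be the pull-back of $\mathcal{M}$ under the map
$X\times\mathbb{C}\to X$, $(p,t)\mapsto g_k(-t)p$. Let $s=1/t$ be the
coordinate at infinity on $X\times\mathbb{P}^1$ and put
$\mathcal{M}'=\psi_s\mathcal{N}$. This is $\Sp\mathcal{M}$ for the constant
family with a non-constant trivialisation, so it is a Hodge module. A class in
$K_0(X\times\mathbb{P}^1)$ has the same restriction to $t=\infty$ as to $t=0$.
Hence $\spc$ is the identity, and $\mc(\mathcal{M}')=\mc(\mathcal{M})$ by
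\eqref{spec}.

Let $U_{k+1}$ act on $X\times\mathbb{P}^1$ diagonally, translating $t$ through
the homomorphism $\tau:U_{k+1}\to U_{k+1}/U_k=\mathbb{C}$. Since
$X\times\mathbb{C}=U_{k+1}\times^{U_k}X$, the complex underlying $\mathcal{N}$
is equivariant. In other words, its pull-backs under the two smooth maps
\[
\operatorname{act},\operatorname{pr}:U_{k+1}\times X\times\mathbb{P}^1
\to X\times\mathbb{P}^1
\]
are isomorphic. The function $s$ pulls back to $s/(1+\tau s)$ and to $s$,
respectively. The ratio of these functions has a logarithm near $s=0$, so they
define isomorphic nearby cycle functors. As nearby cycles commute with smooth
pull-back, $\operatorname{act}^*\mathcal{M}'$ and
$\operatorname{pr}^*\mathcal{M}'$ have isomorphic underlying complexes. For a
perverse sheaf and a connected group this is equivariance.

After $m$ steps we may assume that the underlying perverse sheaf is
$U$-equivariant. The same then holds for each simple subquotient of
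$\mathcal{M}$. Such a subquotient is the intermediate extension of a
polarisable variation of Hodge structure on a cell. The monodromy is trivial,
so the variation is constant by the theorem of the fixed part. Thus
$[\mathcal{M}]=\sum_y[E_y\otimes\IC(X_y)]$ for some Hodge structures $E_y$,
and \eqref{IC} completes the proof.
\end{proof}

\subsection{Fusion operators}

Consider the family over $s\in\mathbb{C}$ which classifies $G$-bundles on the
affine line with a trivialisation away from $\{0,s\}$ and a Borel reduction at
$0$; see \cite{Gaitsgory}. It is ind-projective over $\mathbb{C}$. Its
restriction to $\mathbb{C}^\times$ is $\Gr\times\Fl\times\mathbb{C}^\times$
and its zero fibre is $\Fl$. Taking the closures of the
$Y_u\times X_x\times\mathbb{C}^\times$ we obtain a functor $\Sp$ and a map
$\spc$ from $\Gr\times\Fl$ to $\Fl$. For $F\in K_0(\Gr)[q^{\pm1}]$ define the
\emph{fusion operator} $\Phi_F=\spc(F\boxtimes-)$ on $K_0(\Fl)[q^{\pm1}]$.
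Note that $\chi(1)$ is the class of the base point.

\begin{lemma}\label{lem:fusion}
The operators $\Phi_F$ commute with each other and with the $D_i$, and
$\pi_*\Phi_F\chi(1)=F$. If $F$ is supported in dimension at most $l$ with
$l$-cycle $\xi$, then $\Phi_F\chi(1)$ is supported in dimension at most $l$
with $l$-cycle $j(\xi)$.
\end{lemma}

\begin{proof}
The torus $\mathbb{T}$ acts on the fibres of the family, so all the operators
lift to equivariant K-homology. The latter is free over the representation
ring and surjects onto ordinary K-homology. We may therefore check the
identities on the classes $[w]$ of fixed points. The section through the fixed
point $(t_\lambda,w)$ meets the zero fibre in $t_\lambda w$. Hence
\begin{equation}\label{fixed}
\Phi_{[t_\lambda]}[w]=[t_\lambda w]\,.
\end{equation}
These operators commute, and $\pi_*\Phi_{[t_\lambda]}[1]=[t_\lambda]$.
Localisation on a fibre of $\pi_i$ expresses $D_i[w]$ through $[w]$ and
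$[ws_i]$, with coefficients which depend only on the finite part of
$w\alpha_i$. This finite part is the same for $w$ and $t_\lambda w$, so $D_i$
commutes with \eqref{fixed}.

Finally, $\spc$ respects the dimension of supports and induces the
specialisation of cycles. In equivariant homology the latter obeys
\eqref{fixed} as well, and for $w=1$ this is the definition of $j$.
\end{proof}

\begin{proposition}\label{prop:geometric}
Let $u\in W^0$ and $F_u=\chi'(C_{uw_0})$. Then $B_u$ has coefficients in
$\mathbb{Z}[q^{\pm1}]$, and $\Phi_{F_u}\chi(h)=\chi(B_uh)$ for all $h\in\HH$.
\end{proposition}

\begin{proof}
By \eqref{spec} and \eqref{IC},
\begin{equation}\label{key}
(-1)^{\ell(u)+\ell(x)}\,\Phi_{F_u}\chi(C_x)
=\mc\bigl(\Sp(\IC(Y_u)\boxtimes\IC(X_x))\bigr)\,.
\end{equation}
Take $x=1$. Theorem \ref{thm:degenerate} shows that
$\Phi_{F_u}\chi(1)=\chi(B_u')$ for a unique $B'_u\in\HH$. The elements $T_i+1$
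generate $\HH$, so Lemma \ref{lem:fusion} and \eqref{intertwine} give
\[
\Phi_{F_u}\chi(h)=\chi(B'_uh)\,,\qquad B'_uB'_v=B'_vB'_u\,,\qquad
B'_u\one=C_{uw_0}\,.
\]
The class $F_{s_0}$ has the $1$-cycle $(1-q)\xi_{s_0}$. By the last part of
Lemma \ref{lem:fusion} and Theorem \ref{thm:peterson}(ii), the class
$\chi(B'_{s_0})$ is supported in dimension one with cycle
$(1-q)\sum_in_i[X_{s_i}]$. By \eqref{triangular} the difference
$B'_{s_0}-\Ham$ is therefore a scalar. Hence every $B'_u$ commutes with
$\Ham$, and $B'_u=B_u$ by Theorem \ref{thm:A}(ii) for $\KK=\mathbb{Q}(q)$.
\end{proof}

\subsection{Proof of positivity}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:degenerate} to the Hodge module in \eqref{key}. By
Proposition \ref{prop:geometric} and the injectivity of $\chi$ we find
\[
(-1)^dc_{ux}^{\,y}(q,1)=\sum_p\dim(\operatorname{gr}_F^pE_y)\,q^p\,.
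\]
Now let $a,b$ be indeterminates and give $a,b,T_i$ degree one. Then $\Ham$ and
the $C_x$ are homogeneous, so by uniqueness $B_u$ is homogeneous of degree
$\ell(u)$. Thus
\[
(-1)^dc_{ux}^{\,y}(a,b)=\sum_p\dim(\operatorname{gr}_F^pE_y)\,a^pb^{d-p}\,.
\]
It remains to exclude negative exponents and to prove the symmetry. If $B_u$
had a pole along $a=0$, its most singular coefficient would be a nonzero
charge for the parameters $(0,b)$ over $\mathbb{Q}(b)$ which annihilates
$\one$. This contradicts Corollary \ref{cor:unique}. The same argument applies
to $b=0$. So $B_u$ is defined over $\mathbb{Z}[a,b]$, and so are the
$c_{ux}^{\,y}$. The involution \eqref{bar} changes $\Ham$ by a scalar and
fixes all $C_x$. By uniqueness it fixes $B_u$, and hence each $c_{ux}^{\,y}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
By uniqueness, specialising $a,b$ in $B_u$ gives the canonical charge for the
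specialised parameters. For $a=b=0$ this is $j(\xi_u)$, and (i) follows from
\cite{LS}.

For $(a,b)=(0,1)$ the element $C_x$ is the product of the $T_i+1$ along a
reduced word of $x$, and at $q=0$ the $D_i$ are the Demazure operators. Hence
\eqref{intertwine} gives $\chi(C_x)=[\mathcal{O}_{X_x}]$ at $q=0$. Since then
$C_u\one=C_{uw_0}$, it also gives $F_u=[\mathcal{O}_{Y_u}]$. By Proposition
\ref{prop:geometric},
$\pi_*\Phi_{F_u}\Phi_{F_v}\chi(1)=\sum_wN_{uv}^wF_w$. By \eqref{fixed} the
left hand side is the Pontryagin product of $F_u$ and $F_v$, as this product
is determined by $[t_\lambda][t_\mu]=[t_{\lambda+\mu}]$; see \cite{LSS,LLMS}.
Kato's theorem \cite{Kato} now gives (ii).

In the situation of (iii), Lusztig \cite{Lusztig} showed that Bernstein's
central element attached to the character of $V_\lambda$ maps $C_{w_0}$ to
$(ab)^{-\ell(u)/2}C_{uw_0}$. A central element lies in $\BB$, so it equals
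$(ab)^{-\ell(u)/2}B_u$. These elements multiply like the characters.
\end{proof}

\begin{example}
Let $G=SL_2$ and $u=s_0$. The line $Y_{s_0}$ degenerates to the nodal curve
$X_{s_0}\cup X_{s_1}$. The nearby cycles have four composition factors, namely
$\IC(X_{s_0})$, $\IC(X_{s_1})$ and the Hodge structures $\mathbb{Q}$ and
$\mathbb{Q}(-1)$ at the node. This gives $B_{s_0}=C_0+C_1-(a+b)$, in agreement
with Example \ref{ex:first}. K-theory detects only the first of the two
factors at the node.
\end{example}

\end{document}
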